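# Arboreal Galois groups of full dimension and prime divisors of orbits, without *abc*

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a quadratic polynomial over $\mathbb Q$ with infinite critical orbit, and let $\gamma$ be neither periodic nor postcritical. We prove unconditionally that the splitting field of $f^n(x)-\gamma$ has degree $2^{(1-o(1))2^n}$. Thus the arboreal Galois group has Hausdorff dimension $1$. The previous general lower bound for this degree was singly exponential in $n$. We also prove that the primes dividing any orbit of $f$ have density zero, and that every quadratic polynomial over $\mathbb Q$ is eventually stable at every non-periodic point. For eventually stable pairs, the dimension theorem extends to unicritical polynomials of prime-power degree, and the density theorem extends to generic rational maps of every degree.

## 1. Introduction

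Let $K$ be a number field, let $f\in K(x)$ have degree $d\ge2$, and let $\gamma\in\mathbb P^1(K)$. Put
$$G_n=\operatorname{Gal}\big(K(f^{-n}(\gamma))/K\big).$$
The *arboreal Galois group* is $G_\infty=\varprojlim G_n$. The point $\gamma$ is *postcritical* if $\gamma=f^n(\theta)$ for some critical point $\theta$ and some $n\geq1$. The pair $(f,\gamma)$ is *eventually stable* if $\gamma$ is not periodic and the number of Galois orbits on $f^{-n}(\gamma)$ is bounded in $n$. For $a\in\mathbb P^1(K)$, put
$$\mathcal P(a,\gamma)=\{\mathfrak p:\ f^n(a)\equiv\gamma \bmod \mathfrak p\ \text{ for some $n\ge 0$ with } f^n(a)\ne\gamma\}.$$

Suppose $f=x^q+c$ and $K$ contains the $q$-th roots of unity. Then $G_n$ embeds in the $n$-fold iterated wreath product $W_n$ of $\mathbb Z/q$, which has order $q^{(q^n-1)/(q-1)}$. The (Hausdorff) *dimension* of $G_\infty$ is $\liminf \log|G_n|/\log|W_n|$.

Jones's conjecture [J2, Conjecture 3.11] is the dynamical analogue of Serre's open image theorem. For $f=x^2+c$, it predicts that $[W_n:G_n]$ is bounded if $0$ has infinite orbit and $\gamma$ is neither periodic nor postcritical. Understanding $G_\infty$ is the main motivation for studying primitive prime divisors in critical orbits, as Krieger [Kr] and Ren [R] do. However, the standard route to $G_\infty$ requires primitive divisors of *odd multiplicity*, and in general their existence is known only under *abc*.

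### Previous results

*Size of $G_n$.* Bounded index is known for special families, beginning with Odoni [O], Stoll [S] and Jones [J1]. For quadratic polynomials it also follows from *abc* together with eventual stability [GNT], [J+]. To my knowledge, the best unconditional bound valid for all $x^q+c$ with infinite critical orbit is Pagano's [P, Theorem 1.3]:
$$\log|G_n|\gg n .$$
The expected order of magnitude is $q^n$. Positivity of the dimension in this setting is part of a conjecture of Leung and Petsche [LP, Conjecture 2].

*Prime divisors of orbits.* Density zero of $\mathcal P(a,0)$ was proved for $x^2-x+1$ by Odoni [O], for four families of quadratic polynomials by Jones [J1], and for many maps $x^d+c$ by Hamblen, Jones and Madhu [HJM]. Jones [J1] predicted it for nearly all monic quadratic $f\in\mathbb Z[x]$ with infinite critical orbit.

*Eventual stability.* Jones and Levy [JL] conjectured it for all non-periodic points, and [HJM] and [JL] give sufficient conditions. DeMark et al. [D+] obtained partial results for the family $x^2+1/m$ with $\gamma=0$. Tucker and Zhu [TZ] recently disproved the general conjecture using a power map of degree $6$.

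### New results

**Theorem 1.** *Let $f=x^2+c\in K[x]$, where $c$ is a rational number or an algebraic integer, and let $\gamma\in K$.*

(a) *If $\gamma$ is not periodic, then $(f,\gamma)$ is eventually stable.*

(b) *If $0$ has infinite orbit and $\gamma$ is neither periodic nor postcritical, then*
$$\log_2|G_n|=2^n\Big(1+O\Big(\frac{\log^2n}{n}\Big)\Big).$$

(c) *If $0$ has infinite orbit, then for every $\gamma\in K$ we have $\log|G_n|\gg2^n$ for large $n$, and $\mathcal P(a,\gamma)$ has natural density zero for every $a\in K$.*

Every quadratic polynomial over $\mathbb Q$ is conjugate over $\mathbb Q$ to such an $f$. If any hypothesis of (b) fails, the dimension is less than $1$ by [LP, Corollary 3 and Theorem 4]. So for these maps, **$G_\infty$ has dimension $1$ exactly when Jones's conjecture predicts finite index.** I do not prove finite index itself.

Theorem 1 follows from three more general results. Throughout, $q=p^\nu$ with $p$ prime and $\nu\ge1$. Implied constants may depend on $K$, $f$ and $\gamma$.

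**Theorem 2.** *Let $f=x^q+c\in K[x]$ and $\gamma\in K$. Suppose that $0$ has infinite orbit, $\gamma$ is not postcritical, and $(f,\gamma)$ is eventually stable. Then*
$$\log|G_n|=\log|W_n|+O\big(q^n\log^2 n/n\big).$$

Call a critical point $\theta$ *free* if it has local degree $2$ and satisfies the following condition: whenever $f^i(\theta')=f^n(\theta)$ with $\theta'$ critical and $1\le i\le n$, we have $\theta'=\theta$ and $i=n$. A free critical point has infinite orbit. This genericity condition is modelled on [JKMT].

**Theorem 3.** *Let $f\in K(x)$ have degree $d\geq 2$, and let $(f,\gamma)$ be eventually stable. Suppose that either*

(i) *$f$ has a free critical point, or*

(ii) *the hypotheses of Theorem 2 hold and $K$ contains the $q$-th roots of unity.*

*Then the proportion of elements of $G_n$ that fix a point of $f^{-n}(\gamma)$ tends to $0$, and $\mathcal P(a,\gamma)$ has density zero for every $a\in\mathbb P^1(K)$.*

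Taking $a=\gamma$ shows that the primes modulo which $\gamma$ is periodic have density zero.

**Theorem 4.** *Let $f=x^q+c\in K[x]$. Suppose that some finite place $v$ of $K$ satisfies one of the following:*

(i) *$v(p)>0$ and $v(c)\ge0$;*

(ii) *$v(c)>0$;*

(iii) *$q=2$ and $v(c+2)>0$.*

*Then $(f,\gamma)$ is eventually stable for every non-periodic $\gamma\in K$.*

Case (i) is due to Jones and Levy [JL], and case (ii) with $\gamma=0$ is in [HJM].

### Method

Baker's method supplies prime divisors of the critical orbit that have the right multiplicity but are primitive only within a window of about $\log n$ terms. Taking norms, we deduce that the Galois group above a deep vertex of the preimage tree is maximal for many levels (§3).

The main step is to show that the fields generated by $n$ levels of sibling subtrees intersect in degree at most $\exp O(n^2)$ (§§4–5). The reason is that the corresponding permutation modules have no large common subquotient. Summing these losses over the tree gives Theorem 2. Theorem 3 also comes from passing to deep vertices (§6).

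We use three earlier ideas: Stoll's maximality criterion [S], Jones's use of integral points on curves $Dy^2=g(f^2(x))$ [J1], and Kaloujnine's filtration with its uniseriality criterion (see [CLST]).

### Conventions

For a Galois orbit $\Omega$, write $\Omega_j=f^{-j}(\Omega)$. Call $\Omega$ *stable* if every $\Omega_j$ is a single Galois orbit.

The number of orbits on $f^{-n}(\gamma)$ is non-decreasing in $n$. Hence, for non-periodic $\gamma$, eventual stability means that all orbits in $f^{-l}(\gamma)$ are stable for some $l$, and then for all larger $l$. Eventual stability is preserved by finite extension of $K$ and by replacing $\gamma$ with an iterated preimage.

If $\gamma$ is not periodic, the sets $f^{-m}(\gamma)$ are disjoint. We call their points the *vertices* of level $m$. The *children* of a vertex are its preimages under $f$. The absolute logarithmic height is denoted by $h$.

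## 2. Proof of Theorem 4

Normalize $v(K^\times)=\mathbb Z$, extend $v$ to $\overline K$, and denote reduction by a bar. In all three cases $v(c)\ge0$.

**Case 1: $v(\gamma)<0$.** Every point of $f^{-n}(\gamma)$ has valuation $v(\gamma)/q^n$. The product over a Galois orbit lies in $K$, so each orbit has at least $q^n/|v(\gamma)|$ points. Hence there are at most $|v(\gamma)|$ orbits.

**Case 2: $v(\gamma)\geq 0$, and either $v(p)>0$ or $\bar c=\bar\gamma=0$.** If $v(p)>0$, then $\bar f$ permutes the residue field of $K$. So in both situations $\bar\gamma$ is periodic, say of period $r$, and
$$F(x)=f^r(x+\gamma)-\gamma$$
reduces to $x^{q^r}$. Since $\gamma$ is not periodic, $t=v(F(0))$ is finite, and it is positive.

If $v(x)=t$, then $v(F(x)-F(0))>t$. Therefore $v(F^n(0))=t$ for all $n\geq1$. All roots of $F^n$ have positive valuation, so each monic irreducible factor of $F^n$ has constant term of valuation at least $1$. Thus there are at most $t$ factors.

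**Case 3: the remaining possibilities.** Now $v(p)=0$ and $v(\gamma)\ge0$. Moreover, either $\bar f=x^q$ and $\bar\gamma\neq0$, or $\bar f=x^2-2$.

Suppose that $(f,\gamma)$ is not eventually stable. The vertices whose Galois orbit is not stable then form an infinite subtree. By König's lemma, there is a sequence of such vertices $\beta_n$ with $\beta_0=\gamma$ and $f(\beta_{n+1})=\beta_n$. If $[K(\beta_{n+1}):K(\beta_n)]=q$ for all $n\ge n_0$, the orbit of $\beta_{n_0}$ would be stable. Hence
$$[K(\beta_n):K]=o(q^n).\tag{1}$$

Choose nonzero elements $z_n$ of the algebraic closure of the residue field with $z_{n+1}^q=z_n$, such that $\bar\beta_n=z_n$ if $\bar f=x^q$, and $\bar\beta_n=z_n+z_n^{-1}$ if $\bar f=x^2-2$.

Suppose some $z_m$ has order divisible by $p$. Then the order of $z_n$ is divisible by $q^{n-m}$ for $n\geq m$. A fixed integer greater than $1$ and prime to $p$ has multiplicative order $\gg q^n$ modulo $q^n$. So $z_n$, and hence $\bar\beta_n$, has degree $\gg q^n$ over the residue field of $K$. This contradicts (1).

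Thus every $z_n$ has order prime to $p$, and every $\bar\beta_n$ is periodic under $\bar f$. Also $\bar\beta_n\ne0$; for $x^2-2$ this holds because $0\mapsto-2\mapsto2\mapsto2$ and the residue characteristic is odd. So the $q$ children of $\beta_n$ have distinct reductions. A point has at most one periodic preimage. Therefore $\beta_{n+1}$ is the unique child of $\beta_n$ with periodic reduction.

The same argument applies to each Galois conjugate of the sequence $(\beta_n)$, so all these conjugates coincide. Hence every $\beta_n$ lies in $K$. But the $\beta_n$ are distinct and have bounded height, contradicting Northcott's theorem. ∎

## 3. Galois groups above deep vertices

In §§3–5 we assume the hypotheses of Theorem 2. We also assume that $K$ contains a primitive $q$-th root of unity $\zeta$, since adjoining it changes $|G_n|$ by a bounded factor. Every vertex has $q$ distinct children. For each vertex $w$, the pair $(f,w)$ satisfies the same hypotheses over $K(w)$.

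For a Galois orbit $\Omega\subseteq f^{-l}(\gamma)$ with minimal polynomial $P$, put
$$b_j(\Omega)=\prod_{u\in\Omega_j}(u-c)=\pm P(f^j(c))\in K^\times\qquad(j\ge0).$$
Let $S$ be any finite set of places, including the infinite ones, such that $c,\gamma\in\mathcal O_S$ and $\mathcal O_S$ is a principal ideal domain. Since $P$ divides $f^l(x)-\gamma$ in $\mathcal O_S[x]$, for $\mathfrak p\notin S$ we have
$$\mathfrak p\mid b_j(\Omega)\quad\Longrightarrow\quad f^{l+j}(c)\equiv\gamma\pmod{\mathfrak p}.\tag{2}$$

We use the following consequence of Bérczes–Evertse–Győry [BEG, Theorems 2.1 and 2.2]. Let $F\in\mathcal O_S[x]$ have degree at least $3$ and no multiple roots. Then there is $C_0=C_0(K,S,F,p)$ such that
$$F(x)=Dy^p,\quad x,y,D\in\mathcal O_S,\ D\ne0\quad\Longrightarrow\quad h(x)\le e^{C_0(1+h(D))}.\tag{3}$$

**Lemma 5.** *Fix $\Omega$ and $S$, and write $b_n=b_n(\Omega)$. There is a constant $C$ such that, for every large $n$, some prime $\mathfrak p\notin S$ satisfies*
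$$p\nmid\operatorname{ord}_{\mathfrak p}(b_n),\qquad \mathfrak p\nmid b_{n'}\ \text{ whenever }\ 0<|n-n'|\le\log_qn-C .$$

*Proof.* For $k\ge1$ put $R_k=\prod_{i=1}^k(f^i(\gamma)-\gamma)$. This is nonzero because $\gamma$ is not periodic, and $h(R_k)\ll q^k$. By (2), a prime outside $S$ that divides both $b_n$ and $b_{n'}$, with $0<|n-n'|\le k$, divides $R_k$.

Suppose that every $\mathfrak p\notin S$ with $p\nmid\operatorname{ord}_{\mathfrak p}(b_n)$ divides $R_k$. Then $P(f^n(c))=Dy^p$ with $D,y\in\mathcal O_S$ and $D\mid R_k^{p-1}$. The logarithm of the $S$-norm of $D$ is $O(q^k)$. By Dirichlet's unit theorem, we may multiply $D$ by the $p$-th power of an $S$-unit, adjusting $y$ accordingly, so that $h(D)\ll q^k$.

Apply (3) with $F=P\circ f^2$ and $x=f^{n-2}(c)$. The polynomial $F$ has $q^2|\Omega|\ge4$ roots, all simple. Since $c$ has infinite orbit, it has positive canonical height, so $h(x)\gg q^n$ for large $n$. We obtain $n\ll q^k$. This fails for $k=\lfloor\log_qn-C\rfloor$ if $C$ is large enough. ∎

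### Coordinates on the tree

Choose one child $\tilde u$ of each vertex $u$. The children of $u$ are the points $\zeta^x\tilde u$ with $x\in\mathbb Z/q$. This identifies $\Omega_r$ with $\Omega\times(\mathbb Z/q)^r$.

For $g\in\operatorname{Gal}(\overline K/K)$, define $\alpha(g,u)\in\mathbb Z/q$ by $g(\tilde u)=\zeta^{\alpha(g,u)}\,\widetilde{gu}$. Then
$$g(u,x_0,\dots,x_{r-1})=(gu,\ x_0+\alpha_0,\ \dots,\ x_{r-1}+\alpha_{r-1}),\tag{4}$$
where $\alpha_t=\alpha\big(g,(u,x_0,\dots,x_{t-1})\big)$. When $\Omega$ is a single point, $W_r$ is the group of all maps of this triangular shape.

Put
$$\chi_j(g)=\sum_{u\in\Omega_j}\alpha(g,u)\ \bmod p .$$
The number $y=\prod_{u\in\Omega_j}\tilde u^{\,q/p}$ satisfies $y^p=b_j(\Omega)$ and $g(y)=\zeta^{(q/p)\chi_j(g)}y$. So $\chi_j$ is the Kummer character of $b_j(\Omega)$.

Call $\Omega$ *tight* over $K$ if it is stable and $\chi_j\neq0$ for all $j\geq0$. The second condition says that no $b_j(\Omega)$ is a $p$-th power in $K$. If $\Omega$ is tight, so is every $\Omega_m$.

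**Proposition 6.** *There is a constant $C$ such that the following hold for all large $m$ and all $w\in f^{-m}(\gamma)$.*

(a) *The Galois orbit of $w$ is tight over $K$, and $\{w\}$ is tight over $K(w)$.*

(b) *$\operatorname{Gal}\big(K(f^{-k}(w))/K(w)\big)=W_k$ for $k\le\log_qm-C$.*

*Proof.* Fix $l$ such that all orbits in $f^{-l}(\gamma)$ are stable. The orbit of $w$ is $\Omega_{m-l}$ for one of these finitely many orbits $\Omega$. It is stable, and hence $\{w\}$ is stable over $K(w)$. Moreover,
$$N_{K(w)/K}\,b_j(\{w\})=b_j(\Omega_{m-l})=b_{m-l+j}(\Omega).$$
By Lemma 5, for large $m$ none of these norms is a $p$-th power. This proves (a).

Now let $k\le\log_qm-C$, with $C$ large. By Lemma 5, each of the norms with $0\le j<k$ has a prime divisor outside $S$, of multiplicity prime to $p$, that divides none of the others. So these norms are independent in $K^\times/K^{\times p}$. It follows that $b_0(\{w\}),\dots,b_{k-1}(\{w\})$ are independent modulo $p$-th powers in $K(w)$.

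By Kummer theory, the Galois group in (b) maps onto $\mathbb F_p^k$ under the homomorphism $(\chi_0,\dots,\chi_{k-1}):W_k\to\mathbb F_p^k$. The $p$-group $W_k$ is generated by $k$ elements, one for each level. So the kernel of this homomorphism is its Frattini subgroup, and (b) follows. ∎

## 4. Permutation modules

Write $\mathbb F_p[X]$ for the Galois module of functions $X\to\mathbb F_p$. Call a submodule a *waist* if it is comparable under inclusion with every submodule.

**Lemma 7.** *If $\Omega$ is tight and $r\geq0$, then $M=\mathbb F_p[\Omega_r]$ has a chain of waists*
$$0=M_0\subset M_1\subset\dots\subset M_{q^r}=M,\qquad M_{i+1}/M_i\cong\mathbb F_p[\Omega].$$

*Proof.* The binomial coefficients $\binom xe$ with $0\le e<q$ form a basis of the functions $\mathbb Z/q\to\mathbb F_p$. They satisfy
$$\binom{x+\alpha}{e}=\sum_{k=0}^e\binom \alpha k\binom x{e-k},\qquad \sum_{x\in\mathbb Z/q}\binom xe=\begin{cases}1,&e=q-1,\\0,&e<q-1.\end{cases}\tag{5}$$
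For $i=\sum_{t<r}e_tq^t$ with $0\le e_t<q$, put $\mu_i=\prod_t\binom{x_t}{e_t}$. Every element of $M$ is uniquely a sum $\sum_i\phi_i\mu_i$ with $\phi_i\in\mathbb F_p[\Omega]$. Let $M_i$ consist of the sums involving only $\mu_0,\dots,\mu_{i-1}$.

Let $i\ge1$, and let $s$ be least with $e_s\ne0$. Expand
$$\mu_i\circ g=\prod_{t\ge s}\binom{x_t+\alpha_t}{e_t}$$
using (5). Consider a term in which some $e_t$ with $t>s$ is lowered, and take the largest such $t$. Since $\alpha_t$ depends only on $u,x_0,\dots,x_{t-1}$, this term involves only indices smaller than $\sum_{t'\ge t}e_{t'}q^{t'}\le i-1$. It therefore lies in $M_{i-1}$. So does any term in which only $e_s$ is lowered, by at least $2$. Hence
$$\mu_i\circ g\equiv\mu_i+\alpha_s\,\mu_{i-q^s}\pmod{M_{i-1}}.$$
The last term lies in $M_i$. By the second identity in (5), its coefficient of $\mu_{i-1}$ is $\phi(u)=\sum_{x_0,\dots,x_{s-1}}\alpha_s$. Thus
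$$\mu_i\circ g\equiv\mu_i+\phi\,\mu_{i-1}\pmod{M_{i-1}},\qquad\sum_{u\in\Omega}\phi(u)=\chi_s(g).\tag{6}$$
In particular, each $M_i$ is a submodule and $M_{i+1}/M_i\cong\mathbb F_p[\Omega]$.

The Galois group acts on $\Omega$ transitively, through a $p$-group. So every nonzero submodule of $\mathbb F_p[\Omega]$ contains the constants. Dually, every proper submodule consists of functions with sum zero.

Let $A\subseteq M$ be a submodule, and let $A_i$ be the image of $A\cap M_{i+1}$ in $M_{i+1}/M_i$. Suppose $i\ge1$ and $A_i\ne0$. Then $A$ contains an element
$$z\equiv\mu_i+\psi\mu_{i-1}\pmod{M_{i-1}}.$$
By tightness we can choose $g$ with $\chi_s(g)\ne0$. By (6), the element $z\circ g-z$ lies in $A\cap M_i$. Its coefficient of $\mu_{i-1}$ is $\phi+\psi\circ g-\psi$, which has nonzero sum. Hence $A_{i-1}=\mathbb F_p[\Omega]$.

If $A\neq0$, take the largest $i$ with $A_i\ne0$. Descending induction gives $M_i\subseteq A\subseteq M_{i+1}$. So $A$ is comparable with every member of the chain. ∎

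**Lemma 8.** *Let $\Omega$ and $\Omega'$ be tight over $K$. Suppose that, for some $m$ and $m'$,*
$$|\Omega'_{m'}|\ge2|\Omega_m|\qquad\text{and}\qquad K(\Omega_m)\not\subseteq K(\Omega'_{m'}).$$
*Then, for all $j$ and $j'$, every common subquotient of $\mathbb F_p[\Omega_j]$ and $\mathbb F_p[\Omega'_{j'}]$ has dimension less than $2|\Omega'_{m'}|$.*

*Proof.* Put $N=|\Omega_m|$ and $N'=|\Omega'_{m'}|$. Suppose that a common subquotient $X$ has dimension at least $2N'$. Then $j\ge m$ and $j'\ge m'$.

Write $X=A/B$ with $B\subseteq A\subseteq\mathbb F_p[\Omega_j]$, and apply Lemma 7 to the tight orbit $\Omega_m$. Every $M_i$ with $\dim B\le iN\le\dim A$ lies between $B$ and $A$. So $X$ has a chain of waists with successive quotients $\mathbb F_p[\Omega_m]$. Their dimensions are all the integers of $[0,\dim X]$ in one residue class modulo $N$.

In the same way, $X$ has a second chain of waists, with quotients $\mathbb F_p[\Omega'_{m'}]$ and with dimensions filling a residue class modulo $N'$.

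Since $\dim X\ge2N'$, the second chain has two consecutive members $Y'\subset Z'$. Since $N'\ge2N$, the first chain has two consecutive members $Y\subset Z$ with dimensions in $[\dim Y',\dim Z']$. These submodules are waists, so
$$Y'\subseteq Y\subset Z\subseteq Z'.$$
Thus $\mathbb F_p[\Omega_m]$ is a subquotient of $\mathbb F_p[\Omega'_{m'}]$. Every Galois element fixing $\Omega'_{m'}$ pointwise therefore fixes $\Omega_m$ pointwise. This contradicts the hypothesis. ∎

## 5. Proof of Theorem 2

All children of a given vertex generate the same field over $K$, because $\zeta\in K$.

We use the Schreier refinement theorem in the following form. Suppose a group with operators has two normal series, of lengths $r$ and $r'$. Then it has a series of length at most $rr'$ in which every factor is isomorphic both to a subquotient of a factor of the first series and to a subquotient of a factor of the second.

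**Proposition 9.** *There is a constant $B$ with the following property. Let $u\ne u'$ be children of any vertex $w$, and put $E=K(u)$. For all $j$ and $j'$, every common subquotient of the $\operatorname{Gal}(\overline K/E)$-modules $\mathbb F_p[f^{-j}(u)]$ and $\mathbb F_p[f^{-j'}(u')]$ has dimension at most $B$.*

*Proof.* Suppose first that $w$ has large level. By Proposition 6(a), $\{u\}$ and $\{u'\}$ are tight over $E$. By Proposition 6(b) with $k=3$, some automorphism over $E$ fixes $f^{-2}(u')$ pointwise and acts nontrivially on $f^{-1}(u)$. Lemma 8 over $E$, with $m=1$ and $m'=2$, gives the bound $2q^2$.

Only finitely many $w$ remain, so it suffices to find a bound for each fixed pair $u,u'$. Apply Proposition 6(a) to $(f,u)$ and $(f,u')$ over $E$. This gives $l$ such that all Galois orbits over $E$ in $f^{-l}(u)$ and $f^{-l}(u')$ are tight.

If $j<l$ or $j'<l$, the dimension is at most $q^l$. Otherwise the two modules are direct sums of modules $\mathbb F_p[\Omega_{j-l}]$ and $\mathbb F_p[\Omega'_{j'-l}]$, indexed by the orbits $\Omega\subseteq f^{-l}(u)$ and $\Omega'\subseteq f^{-l}(u')$. By Schreier refinement, it suffices to verify the hypothesis of Lemma 8 for each such pair $\Omega,\Omega'$, in one order or the other.

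Put $r=l+1$. Since $1\leq|\Omega|,|\Omega'|\le q^l$, for all $m$ we have
$$|\Omega'_{m+r}|\ge2|\Omega_m|,\qquad|\Omega_{m+r}|\ge2|\Omega'_m|.$$
The numbers
$$f^i(u)-u',\qquad f^i(u')-u\qquad(0\le i\le r)\tag{7}$$
are nonzero, because $u\neq u'$ and $w$ is not periodic.

The number $b_n(\Omega)$ is a $p$-th power in $E(\Omega_{n+1})$. In Lemma 5 the set $S$ can be enlarged at will. So infinitely many primes of $E$ ramify in $\bigcup_nE(\Omega_n)$. Choose one of them, $\mathfrak p$, such that:

- $c$, $u$ and $u'$ are integral at $\mathfrak p$;
- $p$ and the numbers (7) are units at $\mathfrak p$;
- $\mathfrak p$ is unramified in $E(\Omega\cup\Omega')$.

Let $m\ge1$ be least such that $\mathfrak p$ ramifies in $E(\Omega_m)$ or in $E(\Omega'_m)$. By symmetry, assume that it ramifies in $E(\Omega_m)$. This field is obtained from $E(\Omega_{m-1})$ by adjoining $q$-th roots of the numbers $z-c$ with $z\in\Omega_{m-1}$. So one of these numbers is a non-unit at a prime above $\mathfrak p$. Hence $\mathfrak p\mid b_{m-1}(\Omega)$, and (2) gives
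$$f^{l+m-1}(c)\equiv u\pmod{\mathfrak p}.$$

Suppose $\mathfrak p$ also ramified in $E(\Omega'_{m+r})$. The same reasoning would give $f^{l+m-1+i}(c)\equiv u'$ for some $0\le i\le r$. Then $f^i(u)\equiv u'$, contrary to the choice of $\mathfrak p$. Therefore $E(\Omega_m)\not\subseteq E(\Omega'_{m+r})$, as required. ∎

**Proposition 10.** *Let $u_1,\dots,u_q$ be the children of any vertex, and let $n\ge1$. Put $E=K(u_1)$ and $L_i=K(f^{-n}(u_i))$. Then, for $2\le i\le q$,*
$$\log_p\,[\,L_i\cap (L_1\cdots L_{i-1}):E\,]\le q\nu^2Bn^2 .$$

*Proof.* Let $\Gamma=\operatorname{Gal}(\overline K/E)$ act by conjugation on all the Galois groups below.

An element $g\in\Gamma$ that fixes $f^{-j}(u_i)$ pointwise multiplies the children of each $z\in f^{-j}(u_i)$ by $\zeta^{\alpha(g,z)}$. This embeds the Galois group of level $j+1$ over level $j$, $\Gamma$-equivariantly, in the module of functions $f^{-j}(u_i)\to\mathbb Z/q$. Filter that module by powers of $p$. We find that $\operatorname{Gal}(L_i/E)$ has a normal series of length $\nu n$ whose factors embed in modules $\mathbb F_p[f^{-j}(u_i)]$.

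The group $\operatorname{Gal}(L_1\cdots L_{i-1}/E)$ embeds in $\prod_{i'<i}\operatorname{Gal}(L_{i'}/E)$. It therefore has a normal series of length at most $q\nu n$ whose factors embed in modules $\mathbb F_p[f^{-j'}(u_{i'})]$ with $i'<i$.

The Galois group of the intersection is a quotient of both groups, so it inherits both series. Refining them gives a series of length at most $q\nu^2n^2$. By Proposition 9, each of its factors has order at most $p^B$. ∎

*Proof of Theorem 2.* For a vertex $w$, put
$$\Delta_n(w)=\log|W_n|-\log[K(f^{-n}(w)):K(w)]\ \ge0 .$$
Let $u_1,\dots,u_q$ be the children of $w$. In the notation of Proposition 10, $K(f^{-n-1}(w))=L_1\cdots L_q$, and
$$[L_1\cdots L_q:E]=\frac{\prod_{i=1}^q[L_i:E]}{\prod_{i=2}^q[L_i\cap (L_1\cdots L_{i-1}):E]}.$$
Also $|W_{n+1}|=q|W_n|^q$. So there is a constant $B'$, independent of $w$ and of $n\ge1$, such that
$$\Delta_{n+1}(w)\le\sum_{i=1}^q\Delta_n(u_i)+B'n^2 .$$
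Iterating this inequality from the root gives, for $1\le k\le n$,
$$\Delta_n(\gamma)\le\sum_{w\in f^{-(n-k)}(\gamma)}\Delta_k(w)+B'\sum_{j=k}^{n-1}q^{\,n-1-j}j^2 .$$

For large $n$, take $k=\lfloor\log_q(n/2)-C\rfloor$, with $C$ as in Proposition 6. Then $n-k\geq n/2$, so the first sum vanishes by Proposition 6(b). The second sum is
$$O(q^{n-k}k^2)=O(q^n\log^2n/n).\qquad∎$$

## 6. Proof of Theorem 3

We now assume the hypotheses of Theorem 3. The levels of the tree are disjoint, so only finitely many of them contain a critical point. Every vertex of large level therefore has $d$ children.

The next lemma replaces Proposition 6(b) in case (i). Its last step is the standard computation of inertia in a specialization; compare [Be].

**Lemma 11.** *Suppose that $f$ has a free critical point $\theta$, and fix $n\ge1$. For every vertex $w$ of sufficiently large level, the Galois group of $f^{-n}(w)$ over $K(w)$ contains a transposition.*

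*Proof.* It suffices to prove this after a finite extension of $K$. We may thus assume that $\theta$ and a fixed point of $f$ are $K$-rational, and we move that fixed point to $\infty$. Then $\theta$, the point $\xi=f^n(\theta)$, and all vertices are finite, since none of them is periodic.

Write $f^n=U/V$ in lowest terms, with $U$ monic of degree $d^n>\deg V$. Since $\theta$ is free, $U-\xi V$ has a double root at $\theta$, and all its other roots are simple. Also $V(\theta)\ne0$.

Choose $l$ so large that all orbits in $f^{-l}(\gamma)$ are stable and have at least six points, and no vertex of level at least $l$ is critical. Fix one such orbit $\Omega$. It suffices to treat $w\in\Omega_m$ for large $m$, and we may assume $\xi\notin\Omega_m$.

Choose a finite set $S$ of places outside which:

- $f$ has good reduction and $K(\Omega)/K$ is unramified;
- the points of $\Omega$ are integral and have distinct reductions;
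- $U$, $V$ and $\xi$ are integral, $V(\theta)$ is a unit, and distinct roots of $U-\xi V$ have distinct reductions.

For $\mathfrak p\notin S$ and an extension $v$ of $\operatorname{ord}_{\mathfrak p}$ to $\overline K$, put
$$\lambda_v(x,y)=v(x-y)-\min(0,v(x))-\min(0,v(y)).$$
This equals $\max(0,v(x-y))$ when $x$ or $y$ is integral. Put $x_m=f^m(\xi)$. Good reduction and Gauss's lemma give the usual pullback formula
$$\sum_{z\in\Omega}\lambda_v(x_m,z)=\sum_{w'\in\Omega_m}\lambda_v(\xi,w').\tag{8}$$
The terms on the left are integers, and at most one of them is nonzero.

We claim that, for every large $m$, some such $v$ makes (8) odd. Fix distinct $z_1,\dots,z_6\in\Omega$, and put
$$\rho(x)=\frac{(x-z_1)(x-z_2)(x-z_3)}{(x-z_4)(x-z_5)(x-z_6)}.$$
If (8) is even for every $v$, then $\rho(x_m)$ has even order at every prime of $K(\Omega)$ not above $S$. Such elements lie in finitely many square classes $D$. Each curve $Dy^2=\rho(x)$ has genus $2$, so it has finitely many $K(\Omega)$-points by Faltings's theorem. The $x_m$ are distinct, and the claim follows.

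Take $v$ as in the claim, lying over $\mathfrak p$, and let $w\in\Omega_m$. Since $\Omega_m$ is the set of conjugates of $w$, the right side of (8) equals
$$\sum_{\mathfrak q\mid\mathfrak p}[\kappa(\mathfrak q):\kappa(\mathfrak p)]\,\max\big(0,\operatorname{ord}_{\mathfrak q}(\xi-w)\big),$$
where $\mathfrak q$ runs over primes of $K(w)$ and $\kappa$ denotes the residue field. So for some $\mathfrak q$, the integer $t=\operatorname{ord}_{\mathfrak q}(\xi-w)$ is positive and odd.

Expand $U-wV=(U-\xi V)+(\xi-w)V$ in powers of $x-\theta$. Its first three coefficients have $\mathfrak q$-orders $t$, at least $t$, and $0$. By the Newton polygon, two roots satisfy $\operatorname{ord}_{\mathfrak q}(x-\theta)=t/2\notin\mathbb Z$. Inertia at $\mathfrak q$ exchanges these two roots. All other roots are simple modulo $\mathfrak q$, so inertia fixes them. ∎

*Proof of Theorem 3.* For a vertex $w$, let $H_n(w)$ be the Galois group of $f^{-n}(w)$ over $K(w)$. Let $\pi_n(w)$ be the proportion of its elements that have a fixed point. This is non-increasing in $n$.

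Let $R$ bound the number of Galois orbits on each level. An automorphism with a fixed point on level $m+k$ fixes some vertex $w$ on level $m$, together with a point of $f^{-k}(w)$. Hence
$$\pi_{m+k}(\gamma)\le\sum_{w\in f^{-m}(\gamma)}\frac{\pi_k(w)}{[K(w):K]}\le R\max_{w\in f^{-m}(\gamma)}\pi_k(w).\tag{9}$$

Fix $\varepsilon>0$, and choose $k$ with $(1-3^{-d/\varepsilon})^k<\varepsilon$. Let $w$ have sufficiently large level, and let $1\le n\le k$. Then $H_n(w)$ is transitive. In case (i) it contains a transposition, by Lemma 11. In case (ii) it equals $W_n$, by Proposition 6.

For $g\in H_n(w)$, let $X(g)$ be the number of fixed points of $g$ on $f^{-(n-1)}(w)$. We claim that there is a subgroup $N\subseteq H_n(w)$, acting trivially on $f^{-(n-1)}(w)$, such that in each coset $gN$ the proportion of fixed-point-free elements is at least $3^{-dX(g)}$.

In case (ii), take the kernel of $W_n\to W_{n-1}$. The proportion is then $(1-1/q)^{X(g)}$.

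In case (i), take the subgroup generated by all transpositions in $H_n(w)$. It is the product of the symmetric groups on the blocks of an $H_n(w)$-invariant partition. By transitivity, every block has at least two points. Every block lies in a fibre of $f$, since a transposition that permutes the fibres must exchange two points of one fibre. So $g$ preserves at most $dX(g)$ blocks. A random element of $gN$ induces independent uniform permutations of these blocks, each fixed-point-free with probability at least $1/3$, and it fixes no point of any other block. This proves the claim.

By transitivity, $X$ has mean $1$. Its mean conditional on $X>0$ is therefore $1/\pi_{n-1}(w)$. The claim and Jensen's inequality give
$$\pi_n(w)\le\pi_{n-1}(w)\big(1-3^{-d/\pi_{n-1}(w)}\big).$$
If $\pi_k(w)\ge\varepsilon$, these inequalities for $1\le n\le k$ would give $\pi_k(w)\le(1-3^{-d/\varepsilon})^k<\varepsilon$. So $\pi_k(w)<\varepsilon$ for every $w$ of large level. By (9), $\pi_n(\gamma)\to0$.

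Finally, fix $n$. Only finitely many primes belong to $\mathcal P(a,\gamma)$ because of an iterate $f^j(a)$ with $j<n$. For every other prime of good reduction in $\mathcal P(a,\gamma)$, some $f^{j-n}(a)$ reduces to an $n$-th preimage of $\gamma$ that is rational over the residue field. With finitely many exceptions, Frobenius at such a prime fixes a point of $f^{-n}(\gamma)$. By Chebotarev's theorem, $\mathcal P(a,\gamma)$ has upper density at most $\pi_n(\gamma)$. Now let $n\to\infty$. ∎

## 7. Proof of Theorem 1

**(a)** If $c$ is an algebraic integer, or a rational number with odd denominator, apply Theorem 4(i).

Otherwise write $c=r/s$ in lowest terms, with $s$ positive and even. The numerators of $c$ and $c+2$ are $r$ and $r+2s$. They differ by at least $4$, so they are not both $\pm1$. Hence one of them has a prime divisor, and Theorem 4(ii) or (iii) applies.

**(b)** Combine (a) with Theorem 2, noting that $\log_2|W_n|=2^n-1$.

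**(c)** Every $\gamma$ has a preimage $\beta$ that is neither periodic nor postcritical. Indeed, if $\gamma=c$, take $\beta=0$. Otherwise $\gamma$ has two preimages. At most one is periodic. Since the critical orbit is infinite, at most one is postcritical, and these two possibilities cannot both occur. Applying (b) to $\beta$ over $K(\beta)$ gives $\log|G_n|\gg2^n$.

The critical point $0$ is free. So for non-periodic $\gamma$, the density statement follows from (a) and Theorem 3(i).

Suppose instead that $\gamma$ lies in a cycle $Z$. If $a$ is preperiodic, then $\mathcal P(a,\gamma)$ is finite. Otherwise, for all but finitely many $\mathfrak p\in\mathcal P(a,\gamma)$, the reduced orbit of $a$ starts outside the reduction of $Z$ and later enters it. Since $f^{-1}(Z)=Z\cup(-Z)$, the last point before entry is congruent to $-z$ for some $z\in Z$. Thus, up to a finite set,
$$\mathcal P(a,\gamma)\subseteq\bigcup_{z\in Z}\mathcal P(a,-z).$$
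Each $z\in Z$ is nonzero, so $-z$ is not periodic. Each set on the right therefore has density zero. ∎
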